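# Linear-Degree Extractors for Every Min-Entropy Using Algebraic Soft-Decision Decoding

Claude

*Autonomous unpublished manuscript*

**Abstract.** Seeded extractors whose degree is linear in the source length are studied by means of algebraic soft-decision decoding. A multiplicity assignment strategy is first given for constant-rate codes in which a constant fraction of the bits of every symbol may be unknown. It forces multilinear relations on all messages that fit the received information. A precoder built from Frobenius powers is then shown to leave few messages that satisfy these relations. As an application, explicit strong extractors with constant error and seed length $\log n+O(1)$ are obtained for every min-entropy $k\le n$. Their output length is $\Omega(\max\{k^{1-\delta},\,k/\log^{2+\delta}n\})$ for any fixed $\delta>0$. This solves the problem of extracting $k^{\Omega(1)}$ bits with linear degree. The stronger goal of $\Omega(k)$ bits is missed by a polylogarithmic factor.

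## I. Introduction

An extractor turns an $n$-bit source of min-entropy $k$ into $m$ nearly uniform bits with the help of a short random seed. The number $D$ of seeds is called the degree. Many applications run through all the seeds, so their cost is proportional to $D$. For constant error, $D=\Omega(n-k)$ is necessary, and a random function achieves $D=O(n)$ with $m=k-O(1)$ [2], [3]. Matching this degree explicitly is a long-standing problem. Vadhan [4, Ch. 6] asks for explicit extractors with seed length $\log n+O(1)$ and output length $\Omega(k)$, or even just $k^{\Omega(1)}$.

Seed length $O(\log n)$ is well understood [5]–[7], but it gives a degree that is only polynomial in $n$. Ta-Shma, Zuckerman and Safra [8] reached seed length $\log n+O(\log m)$ for $k$ above roughly $m\sqrt n$, and $\log n+O(\log\log n)$ for $k=\Omega(n)$. Shaltiel and Umans [9] reached $(1+\alpha)\log n$ for any fixed $\alpha>0$, with a polynomial loss in the output length. Zuckerman [10] obtained linear degree when $k=\Omega(n)$. To our knowledge, linear degree with output length $k^{\Omega(1)}$ was not known even for $k=\sqrt n$.

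Extractors are closely tied to soft-decision decoding [11]. The algebraic decoders of [12], [13] were extended to several variables by Parvaresh and Vardy [14], to folded codes by Guruswami and Rudra [15], and to algebraic-geometric codes by Guruswami and Patthak [16]. Guruswami, Umans and Vadhan [7] turned such decoders into condensers. However, the codes they use have vanishing rate, which is paid for in the degree. The recent capacity results for Reed–Solomon (RS) codes [17], [18] concern a constant number of candidates per symbol, whereas extractors require exponentially many.

In this paper, we construct linear-degree extractors for every min-entropy. Our multiplicity assignment resembles the bit-level viewpoint of Jiang and Narayanan [1]: a symbol with some unknown bits should not be erased, but replaced by its list of candidates, all with equal multiplicity. In their analysis, a symbol with $i$ unknown bits is worth $2^{-i}$ of a known symbol. We also use equal multiplicities, and give each small piece of a symbol its own interpolation variable, as in [14]–[16]. A constant fraction of unknown bits then costs only a constant factor in rate. The main new ingredient is a constant-rate precoder that turns the resulting relations into a bound on the list size. It works when the pieces have constant size, which is what brings the source within reach of [10].

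Section II reviews extractors and the algebraic background. Section III gives the multiplicity assignment strategy (MAS), and Section IV analyzes the precoder. Section V combines the two into condensers. The extractor and the main result, Theorem 4, appear in Section VI. Section VII concludes.

## II. Extractors and Algebraic Soft-Decision Decoding

This section fixes notation and collects the known results that we use. Vectors are underlined and logarithms are to base 2. A map on $n$-bit inputs is *explicit* if it is computable deterministically in time $\mathrm{poly}(n)$, preprocessing included. Implied constants depend only on the fixed parameters $\epsilon,\delta\in(0,1)$ and $u$.

### A. Extractors and Condensers

A *$k$-source* is a random variable that takes no value with probability above $2^{-k}$. Distance means statistical distance.

**Definition 1.** A map $\mathrm{Ext}:\{0,1\}^n\times[D]\to\{0,1\}^m$ is a *strong $(k,\epsilon)$-extractor* of degree $D$ if, for every $k$-source $X$, the distance of $\mathrm{Ext}(X,i)$ from uniform is at most $\epsilon$ on average over $i\in[D]$.

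**Definition 2.** A map $\mathrm{Con}:\{0,1\}^n\times[D]\to\{0,1\}^{n'}$ is a *$(k\to k',\epsilon)$-condenser* if, for every $k$-source $X$, the distance of $\mathrm{Con}(X,i)$ from the nearest $k'$-source is at most $\epsilon$ on average over $i$. Its *overhead* is $Dn'/n$.

A condenser may be followed by another condenser or by an extractor, with an independent seed. The errors add by the triangle inequality. The degrees multiply, and so do the overheads.

**Lemma 1** ([10, Theorem 1.2]). For all constants $\beta,\epsilon>0$ there are explicit strong $(\beta n,\epsilon)$-extractors of degree $O(n)$ and output length $\Omega(n)$, with constants depending on $\beta$ and $\epsilon$.

It therefore suffices to reach a constant entropy rate with constant overhead, without losing too much entropy.

### B. Codes with Partly Known Symbols

**Definition 3.** A code $\Gamma$ with $D$ symbols is *$(\epsilon,\ell,L)$-list recoverable* if the following holds for all candidate sets $S_1,\dots,S_D$ of size at most $\ell$. At most $L$ messages $x$ satisfy $\Gamma(x)_i\in S_i$ for $\epsilon D$ or more indices $i$.

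The next lemma is standard [7], [11].

**Lemma 2.** Let $\Gamma$ be $(\epsilon,2^{k'},L)$-list recoverable, with $n'$-bit symbols and $k'\le n'$. Then $(x,i)\mapsto\Gamma(x)_i$ is a $(k\to k',2\epsilon)$-condenser for every $k\ge\log(L/\epsilon)$.

*Proof.* Given a $k$-source $X$, let $S_i$ be the set of values that $\Gamma(X)_i$ takes with probability above $2^{-k'}$. Then $|S_i|\le 2^{k'}$. The messages that agree with these sets in at least $\epsilon D$ positions have total probability at most $L2^{-k}\le\epsilon$. Hence $\Pr[\Gamma(X)_i\in S_i]\le2\epsilon$ on average over $i$. Moving at most this much mass to other values turns $\Gamma(X)_i$ into a $k'$-source. ∎

### C. Evaluation Systems

An *evaluation system* over $\mathbb F_q$ consists of:

- a function field of genus $g$ with constant field $\mathbb F_q$;
- distinct rational places $P_\infty,P_1,\dots,P_N$;
- a place $P_*\ne P_\infty$ of degree $\kappa$, with residue field $\mathbb K=\mathbb F_{q^\kappa}$.

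Let $\mathcal L(a)$ be the space of functions whose only pole is $P_\infty$, of order at most $a$. We use three consequences of the Riemann–Roch theory [22]. First, $\dim\mathcal L(a)\ge a+1-g$. Second, a nonzero function in $\mathcal L(a)$ has at most $a$ zeros, counted with multiplicity. Third, evaluation at $P_*$ maps $\mathcal L(a)$ onto $\mathbb K$ when $a\ge\kappa+2g$.

For the rational function field $\mathbb F_q(T)$, we have $g=0$, and $\mathcal L(a)$ consists of the polynomials of degree at most $a$.

## III. Multiplicity Assignment for Symbols with Many Unknown Bits

In this section, a symbol is a vector in $\mathbb F_q^s$ and may have $2^{s/8}$ candidates. Throughout the paper, $s_0=\lceil19\log(20/\epsilon)\rceil$.

### A. The Proposed MAS

*Proposed Multiplicity Assignment Strategy:* Use one variable for each of the $s$ components, and interpolate a polynomial that is multilinear in these variables. Assign multiplicity $M=\lceil s/4\rceil$ to every candidate of every symbol.

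**Theorem 1.** Take an evaluation system and an integer $a$ with $g,a\le\epsilon N/10$. Let $s\ge s_0$, and let $S_1,\dots,S_N\subseteq\mathbb F_q^s$ have size at most $2^{s/8}$. Then there is a nonzero multilinear polynomial $\bar Q\in\mathbb K[Z_1,\dots,Z_s]$ with the following property. If $\underline f\in\mathcal L(a)^s$ satisfies $\underline f(P_i)\in S_i$ for at least $\epsilon N$ indices $i$, then $\bar Q(\underline f(P_*))=0$.

*Proof.* Write $Z^U=\prod_{j\in U}Z_j$ and $b=\lfloor\epsilon sN/10\rfloor$. We look for
$$Q=\sum_{U\subseteq[s]}c_UZ^U,\qquad c_U\in\mathcal L(b).$$
These polynomials form a space of dimension at least $2^s(b+1-g)\ge2^s\epsilon sN/20$.

For each $i$ and each $\underline v\in S_i$, expand $Q(\underline Z+\underline v)=\sum_Uc_{U,\underline v}Z^U$. Whenever $|U|<M$, require $c_{U,\underline v}$ to vanish at $P_i$ to order at least $M-|U|$.

Such a set $U$ has size below $s/4$, so there are at most $2^{0.82s}$ of them by the entropy bound. The cost, that is, the number of linear constraints, is therefore at most
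$$N\cdot2^{s/8}\cdot s\,2^{0.82s}=sN2^{0.945s}.$$
Since $s\ge s_0$, we have $2^{0.055s}>20/\epsilon$. So the cost is smaller than the dimension, and a nonzero $Q$ exists.

Suppose $\underline f(P_i)=\underline v\in S_i$. Then $Q(\underline f)=\sum_Uc_{U,\underline v}(\underline f-\underline v)^U$ vanishes at $P_i$ to order at least $M$. With $\epsilon N$ such indices, $Q(\underline f)$ has at least $\epsilon sN/4$ zeros. It lies in $\mathcal L(b+sa)$, and $b+sa\le\epsilon sN/5$. Hence $Q(\underline f)=0$.

Finally, divide $Q$ by a coefficient of least valuation at $P_*$ and reduce at $P_*$. The result is the required $\bar Q$. ∎

### B. Application to Folded RS Codes

The following corollary is essentially the argument of [15], with parameters chosen for our purpose.

**Corollary 1.** There is a constant $C$ such that, for $C\log n\le k\le n$, there is an explicit $(k\to k',2\epsilon)$-condenser with constant overhead. Its output length satisfies $k/2\le n'\le k$, and $k'=\Omega(n'/\log n)$.

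*Proof.* Let $q$ be the least power of 2 above $12n/\epsilon$, and let $\gamma$ generate $\mathbb F_q^*$. Put
$$s=\left\lfloor\frac{k}{2\log q}\right\rfloor,\quad a=\left\lceil\frac n{\log q}\right\rceil,\quad D=\left\lceil\frac{10a}{\epsilon s}\right\rceil,\quad N=Ds.$$
For large $C$ we have $s\ge s_0$. Also $s\le a$, so $N\le11a/\epsilon<q$.

View the input as a polynomial $f$ of degree less than $a$. For $0\le t<D$, symbol $t$ lists the $2s$ values $f(\gamma^i)$ with $ts\le i<ts+2s$. Thus $n'=2s\log q$ lies between $k/2$ and $k$, and $Dn'=2N\log q=O(n)$.

Suppose each symbol has at most $2^{s/8}$ candidates. Consider
$$\underline f=\big(f(T),f(\gamma T),\dots,f(\gamma^{s-1}T)\big)$$
at the points $\gamma^0,\dots,\gamma^{N-1}$. Symbol $t$ determines $\underline f(\gamma^i)$ for $ts\le i<ts+s$. So each point inherits at most $2^{s/8}$ candidates, and agreement in $\epsilon D$ symbols gives agreement at $\epsilon N$ points.

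A root $\xi$ of $T^{q-1}-\gamma$ satisfies $\xi^{q^j}=\gamma^j\xi$. It therefore has degree $q-1$ and defines a place $P_*$. The element $x=f(\xi)$ determines $f$, and $f(\gamma^j\xi)=x^{q^j}$. By Theorem 1, $x$ is a root of $\bar Q(Y,Y^q,\dots,Y^{q^{s-1}})$. This polynomial is nonzero and has degree below $q^s$. So the list size is at most $q^s\le2^{k/2}$, and Lemma 2 applies with $k'=s/8$. ∎

**Remark 1.** Folding needs a field of size comparable to $n$, so Corollary 1 stops at entropy rate about $1/\log n$. The next section replaces folding by a structure that allows the constant field to stay fixed.

## IV. List Size Analysis of a Frobenius Precoder

Let $\mathbb K$ be a finite field of characteristic 2 with $|\mathbb K|>6s$, and let $\omega\in\mathbb K$ have multiplicative order at least $6s$. Fewer than $36s^2$ elements have smaller order, so $\omega$ can be found by search. We identify $\underline y\in\bar{\mathbb K}^s$ with a polynomial $y(T)$ of degree less than $s$.

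**Definition 4.** For $1\le r\le s$, put $J=\lceil2s/r\rceil$. The *block* $\mathcal B_r$ consists of the coordinates
$$z_{j,i}(\underline y)=\lambda_{j,i}(\underline y)^{2^j},\qquad\lambda_{j,i}(\underline y)=y(\omega^{2rj+i}),$$
for $0\le j<J$ and $0\le i<2r$. We call $j$ the *level*.

A block has $2rJ\le6s$ coordinates. Its linear forms come from the subspace design of Guruswami and Kopparty [21]. The proof of the property we need is recalled in Appendix A.

**Lemma 3** ([21]). Let $W\subseteq\bar{\mathbb K}^s$ be a subspace of dimension $r$. Let $\rho_j$ be the rank on $W$ of the forms of level $j$ in $\mathcal B_r$. Then $\sum_j\rho_j\ge s$.

The forms of different levels may be dependent. The next lemma shows that the Frobenius powers remove this dependence.

**Lemma 4.** Let $V\subseteq\bar{\mathbb K}^s$ be an irreducible variety of dimension at least $r$. Then $\mathcal B_r$ contains $s$ coordinates such that no nonzero multilinear polynomial in them vanishes on $V$.

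*Proof.* Let $\underline y_0$ be a smooth point of $V$, and let $d=\dim V$. The completed local ring at $\underline y_0$ is $\bar{\mathbb K}[[t_1,\dots,t_d]]$.

Apply Lemma 3 to an $r$-dimensional subspace of the tangent space. We obtain index sets $I_j$ with $\sum_j|I_j|=s$ such that, for each $j$, the forms $\lambda_{j,i}$ with $i\in I_j$ are independent on the tangent space. Let $\ell_{j,i}$ be the linear term of the power series $\lambda_{j,i}-\lambda_{j,i}(\underline y_0)$. For each fixed $j$, the forms $\ell_{j,i}$ with $i\in I_j$ are linearly independent.

In characteristic 2,
$$z_{j,i}-z_{j,i}(\underline y_0)=\big(\lambda_{j,i}-\lambda_{j,i}(\underline y_0)\big)^{2^j}.$$
So the multilinear monomials in these shifted coordinates have lowest-degree terms
$$\prod_j\Big(\prod_{i\in U_j}\ell_{j,i}\Big)^{2^j},\qquad U_j\subseteq I_j.\tag{1}$$

We show by induction on the number of levels that the polynomials (1) are linearly independent. With no levels, the only one is the constant 1. Otherwise, since $\bar{\mathbb K}$ is perfect, any linear relation among them can be written as
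$$\sum_{U_0\subseteq I_0}\Big(\prod_{i\in U_0}\ell_{0,i}\Big)A_{U_0}^2=0.$$
Here $A_{U_0}$ is a linear combination of the analogous products over the levels $j\ge1$, with exponents $2^{j-1}$. Its coefficients are the square roots of the original ones.

Extend the forms $\ell_{0,i}$, $i\in I_0$, to a system of linear coordinates. In these coordinates every monomial of $A_{U_0}^2$ has even exponents. The summands for different $U_0$ therefore share no monomial, and each $A_{U_0}$ is zero. By induction, all coefficients are zero.

Power series whose lowest-degree terms are linearly independent are themselves linearly independent. Shifting the variables maps nonzero multilinear polynomials to nonzero multilinear polynomials. The lemma follows. ∎

We now use several blocks to lower the dimension in steps.

**Theorem 2.** Let $s=r_0\ge r_1\ge\dots\ge r_u\ge1$ and $\mathcal Y\subseteq\mathbb K^s$. Suppose that, for every $b\in[u]$ and every choice of $s$ coordinates of $\mathcal B_{r_b}$, some nonzero multilinear polynomial in those coordinates vanishes on $\mathcal Y$. Then
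$$\log|\mathcal Y|\le\sum_{b=1}^ur_{b-1}\Big(\log s+\frac{2s}{r_b}\Big)+(r_u-1)\log|\mathbb K|.\tag{2}$$

*Proof.* We maintain a finite family of irreducible varieties that covers $\mathcal Y$, starting with $\bar{\mathbb K}^s$, which has degree 1. We use Bézout's inequality in the following form [27]. If an irreducible variety $V$ is not contained in a hypersurface of degree at most $\Delta$, then the components of the intersection have dimension $\dim V-1$ and total degree at most $\Delta\deg V$.

At the start of phase $b$, all members have dimension at most $r_{b-1}$. Let $V$ be a member of dimension at least $r_b$. Lemma 4 and the hypothesis give a polynomial in $\underline y$ that vanishes on $\mathcal Y$ but not on $V$. Its degree is at most
$$s2^{J-1}\le\Delta_b:=s2^{2s/r_b}.$$
In one round, we replace every such $V$ by the components of its intersection with the corresponding hypersurface. This multiplies the total degree by at most $\Delta_b$. After at most $r_{b-1}$ rounds, all members have dimension less than $r_b$.

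After phase $u$, we cut in the same way with the hypersurfaces $y_i^{|\mathbb K|}=y_i$. They all contain $\mathcal Y$, and no variety of positive dimension lies in all of them. After at most $r_u-1$ further rounds, only points remain. Their number is at most $|\mathbb K|^{r_u-1}\prod_b\Delta_b^{r_{b-1}}$. ∎

**Remark 2.** Using powers of very different degrees to make intersections small is the idea behind the evasive sets of [19], [20]. Those sets use a different degree for each coordinate. Here about $r$ coordinates share each degree, and $r$ is matched to the current dimension. This is what makes (2) nearly linear in $s$.

## V. Condensers with Constant Overhead

### A. The Precoded Code

Take an evaluation system in characteristic 2, and put $a=\kappa+2g$. Fix a linear map $\mathbb K\to\mathcal L(a)$, $z\mapsto f_z$, with $f_z(P_*)=z$. Such a lifting was used in [16].

To encode $\underline y\in\mathbb K^s$, compute all coordinates $z$ of the blocks $\mathcal B_{r_1},\dots,\mathcal B_{r_u}$. Symbol $i$ lists the values $f_z(P_i)$, padded with zeros to $6us$ elements of $\mathbb F_q$. The message has $s\kappa\log q$ bits, and the codeword has $6usN\log q$ bits.

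**Theorem 3.** Suppose $\kappa+2g\le\epsilon N/10$, $s\ge s_0$ and $q^\kappa>6s$. Then the precoded code is $(\epsilon,2^{s/8},L)$-list recoverable, where $\log L$ is the right-hand side of (2).

*Proof.* Fix the candidate sets, and let $\mathcal Y$ be the set of messages with at least $\epsilon N$ agreements. Choose any $s$ coordinates of one block, and project the candidates onto them. Projection neither enlarges the sets nor destroys an agreement. Theorem 1 then gives a nonzero multilinear polynomial that vanishes at the values $f_z(P_*)=z$ of these coordinates, for every message in $\mathcal Y$. So Theorem 2 applies. ∎

### B. The Rational Function Field

With $r_u=1$, the bound (2) does not depend on the length of the code. This handles very small entropy.

**Corollary 2.** Fix an integer $u\ge1$. For all sufficiently large $k$ and all $n\ge k$, there is an explicit $(k\to k',2\epsilon)$-condenser with constant overhead, with $k'=\Theta(k^{u/(u+1)})$ and output length $O(k'\log n)$.

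*Proof.* Take $r_b=\lceil s^{1-b/u}\rceil$. Then $r_u=1$ and $r_{b-1}/r_b\le2s^{1/u}$. So (2) is at most $C_us^{1+1/u}$ for a constant $C_u\geq1$. Put
$$s=\big\lfloor(k/2C_u)^{u/(u+1)}\big\rfloor,\qquad k'=s/8,$$
so that $\log L\le k/2$.

Let $q$ be the least power of 2 above $12n/\epsilon$. If $n\le s\log q$, the identity map already has the stated properties. Otherwise use $\mathbb F_q(T)$ with
$$\kappa=\left\lceil\frac n{s\log q}\right\rceil,\qquad N=\left\lceil\frac{10\kappa}\epsilon\right\rceil<q.$$
The place $P_*$ comes from an irreducible polynomial of degree $\kappa$, which can be found deterministically in characteristic 2 [23]. Theorem 3 and Lemma 2 give the condenser. Its output length is $6us\log q$, and its overhead is at most $132u/\epsilon$. ∎

### C. A Fixed Constant Field

To reach a constant entropy rate, $q$ must stay fixed. The following lemma is proved in Appendix B.

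**Lemma 5.** There is a power of two $q$, depending only on $\epsilon$ and $\delta$, with the following property. For every sufficiently large integer $\kappa_1$, one can construct in time $\mathrm{poly}(\kappa_1)$ an evaluation system over $\mathbb F_q$, together with its lifting and evaluation maps, such that
$$\kappa_1\le\kappa\le2\kappa_1^{1+\delta/2},\qquad\kappa+2g\le\epsilon N/10,\qquad N=O(\kappa).$$

**Corollary 3.** There is a constant $C$ with the following property. Let $k\le n$ and $\tau=n/k+\log n$, and suppose $n\ge C\tau^{2+\delta}$. Then there is an explicit $(k\to k',2\epsilon)$-condenser with constant overhead, with $k'=\Omega(n/\tau^{2+\delta})$ and output length $O(k')$.

*Proof.* Apply Lemma 5 with $\kappa_1=\lceil C_1\tau^2\rceil$, for a large constant $C_1\ge576$. Then $576\tau^2\le\kappa=O(\tau^{2+\delta})$.

Put $s=\lceil n/(\kappa\log q)\rceil$. For large $C$ we have $s_0\le s\le2n/(\kappa\log q)$. Also $q^\kappa>6s$, since $\kappa\ge576\log^2n$.

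Use one block, with $r_1=\lceil s/\sqrt\kappa\rceil$. By Theorem 3,
$$\log L\le s\log s+2s\sqrt\kappa+s\sqrt\kappa\log q\le\frac{2n\log n}{\kappa}+\frac{6n}{\sqrt\kappa}\le\frac{n}{2\tau}\le\frac k2.$$
Since $k\ge n/\tau\ge C$, Lemma 2 applies with $k'=s/8$. The output length is $6s\log q=O(k')$, and $N\cdot6s\log q=O(n)$. ∎

## VI. The Linear-Degree Extractor

### A. The Generic Algorithm

Every step below uses an independent seed, and is run with $\epsilon/10$ in place of $\epsilon$. Fix $u$ such that $\theta=(u/(u+1))^3>1-\delta$.

**Algorithm 1: Extraction with linear degree**

- **Step 1 (Selection).** If $k/\log^{2+\delta}n\ge k^{1-\delta}$, go to Step 2. Otherwise go to Step 3.
- **Step 2 (Folding).** Apply Corollary 1, and go to Step 4.
- **Step 3 (Precoding).** Apply Corollary 2 three times. If $k<\sqrt{\log\log n}$, apply an extractor found by exhaustive search and stop. Otherwise go to Step 4.
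- **Step 4 (Constant entropy rate).** Apply Corollary 3.
- **Step 5 (Extraction).** Apply Lemma 1.

### B. Performance Analysis

**Theorem 4.** For all $\epsilon,\delta\in(0,1)$ there is a constant $C$ such that, for all $n\ge2$ and $1\le k\le n$, there is an explicit strong $(k,\epsilon)$-extractor on $n$ bits with degree at most $Cn$ and output length
$$m=\left\lfloor\frac1C\max\Big\{k^{1-\delta},\ \frac{k}{\log^{2+\delta}n}\Big\}\right\rfloor.$$

*Proof.* We may assume that the maximum exceeds any given constant, since otherwise a large $C$ makes $m=0$. Surplus output bits can be discarded.

Algorithm 1 uses at most four condensers and one extractor, so its error is at most $9\epsilon/10$. The condensers together have constant overhead. If their final output has $n^*$ bits, the product of their degrees is therefore $O(n/n^*)$. The extractor will have degree $O(n^*)$, so the total degree is $O(n)$. It remains to check the hypotheses and the output length in each case.

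*Case 1: Step 2 is used.* Corollary 1 gives length $\Theta(k)$ and entropy rate $\Omega(1/\log n)$. So Corollary 3 applies with $\tau=O(\log n)$. It gives entropy $\Omega(k/\log^{2+\delta}n)$ at a constant entropy rate. Lemma 1 extracts a constant fraction of this entropy.

For the other two cases, let $n_i$ and $k_i$ be the length and entropy after $i$ applications of Corollary 2, with $n_0=n$. Then $k_3=\Theta(k^\theta)$ and $n_i=O(k_i\log n_{i-1})$. It follows that
$$n_3=O\big(k_3(\log k+\log\log\log n)\big).\tag{3}$$

*Case 2: Step 3 is used and $k\ge\sqrt{\log\log n}$.* By (3), $n_3=O(k_3\log k)$. So Corollary 3 applies with $\tau=O(\log k)$. After Lemma 1, the output length is $\Omega(k^\theta/\log^{2+\delta}k)$, which is $\Omega(k^{1-\delta})$.

*Case 3: Step 3 is used and $k<\sqrt{\log\log n}$.* Since $k$ is large, so is $n$, and (3) gives $n_3\le\frac12\log\log n$. By the probabilistic method [4], there is a strong $(\lfloor k_3\rfloor,\epsilon/10)$-extractor on $n_3$ bits with degree $O(n_3)$ and output length $\lfloor k_3/2\rfloor=\Omega(k^{1-\delta})$.

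Its table has $O(n_3^22^{n_3})=o(\log n)$ bits, so all tables can be enumerated. A table needs to be tested only on sources that are uniform on a subset, and there are at most $2^{2^{n_3}}\le n$ of these. The search therefore takes polynomial time. ∎

**Remark 3.** To use bit strings as seeds, take $\lceil\log D\rceil$ random bits and reduce them modulo $D$. This at most doubles the error, and the seed length is $\log n+O(1)$. For $k\le n/2$, $m\geq1$ and $\epsilon<1/2$, this is optimal up to the additive constant [2], [3].

### C. Discussions

The MAS alone does not bound the list size.

*Example 1:* Omit the precoder, and lift the $s$ components of $\underline y$ directly. Consider the messages in which only the first $t=\lfloor s/(8\log q)\rfloor$ components may be nonzero. Each symbol then has at most $2^{s/8}$ possible values, yet there are $q^{\kappa t}$ such messages. The logarithm of the list size is thus a constant fraction of the input length, and nothing is gained for $k=o(n)$.

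The entropy loss of our extractor has two main sources. Corollary 1 gains $s/8$ bits from a list of size $q^s$, which costs a factor of order $\log n$. The term $s\log s$ in (2) then forces $\kappa$ to be of order at least $\log^2n$ in Corollary 3, when $k$ is polynomial in $n$. An output length of $\Omega(k)$ would require removing both losses.

Theorem 4 also gives averaging samplers. Let $\phi:\{0,1\}^m\to[0,1]$. Fewer than $2^{k+1}$ inputs $x$ can make the average of $\phi(\mathrm{Ext}(x,i))$ over $i$ differ from the mean of $\phi$ by more than $\epsilon$. Otherwise the inputs that err in the more common direction would form a $k$-source violating Definition 1. So, for any fixed $\delta>0$, $n$ random bits yield $O(n)$ samples with failure probability $2^{-n+O(m^{1+\delta})}$.

## VII. Conclusion

We have analyzed algebraic soft-decision decoding of constant-rate codes whose symbols have exponentially many candidates. Equal multiplicities give multilinear relations, and a Frobenius precoder leaves few messages that satisfy them. The resulting extractors have seed length $\log n+O(1)$ for every min-entropy. They output $\Omega(k^{1-\delta})$ bits, and always come within a factor $O(\log^{2+\delta}n)$ of the full entropy. Whether $\Omega(k)$ bits can be extracted explicitly with this seed length for all $k$ is not settled here.

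## Appendix A: Proof of Lemma 3

Let $w_1,\dots,w_r$ be a basis of $W$ with distinct degrees $d_1,\dots,d_r<s$. Define
$$\Delta(T)=\det\big(w_a(\omega^bT)\big)_{1\le a\le r,\ 0\le b<r}.$$
Its degree is at most $r(s-1)$. The coefficient of $T^{d_1+\dots+d_r}$ is a nonzero multiple of the Vandermonde determinant of the distinct elements $\omega^{d_a}$. Hence $\Delta\ne0$. A change of basis only scales $\Delta$.

Fix a level $j$. A subspace of $W$ of dimension $r-\rho_j$ vanishes at $\omega^{2rj+i}$ for all $0\le i<2r$. Choose a basis of $W$ that extends a basis of this subspace. At each point $T=\omega^{2rj+i}$ with $0\le i\le r$, the corresponding $r-\rho_j$ rows of the matrix vanish. So $\Delta$ has a zero of order at least $r-\rho_j$ there.

These points are distinct for distinct pairs $(j,i)$. Therefore
$$(r+1)\sum_j(r-\rho_j)\le r(s-1),$$
which gives $\sum_j\rho_j\ge rJ-s\ge s$. ∎

## Appendix B: Proof of Lemma 5

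Let $h=2^e$, with $e\ge1+2/\delta$ and $h\ge41/\epsilon$, and put $q=h^2$. We use the tower of Garcia and Stichtenoth [24], given by $F_1=\mathbb F_q(x_1)$ and
$$F_{j+1}=F_j(x_{j+1}),\qquad x_{j+1}^h+x_{j+1}=\frac{x_j^h}{x_j^{h-1}+1}.\tag{4}$$
The following facts are known [24].

- Each step has degree $h$.
- The pole of $x_1$ is totally ramified, and gives the rational place $P_\infty$.
- The field $F_j$ has $N_j=(h-1)h^j$ rational places above the points $x_1\in\mathbb F_q\setminus\mathbb F_h$.
- The genus satisfies $g_j\le h^j$, so $2g_j\le\epsilon N_j/20$.

A basis of $\mathcal L(a)$, and its values at a given place other than $P_\infty$, can be computed deterministically in time polynomial in $N_j$, $a$ and the degree of the place [25], [26]. It remains to find a place $P_*$ of suitable degree.

Let $\kappa_1\ge N_1$, and construct an element $\xi_1$ of degree $\kappa_1$ over $\mathbb F_q$ [23]. Given $\xi_j\notin\mathbb F_q$, let $\xi_{j+1}$ be a root of (4) with $x_j=\xi_j$.

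We first check that $\xi_{j+1}\notin\mathbb F_q$, so that the process can continue. Otherwise $\xi_{j+1}^h+\xi_{j+1}\in\mathbb F_h$. The right-hand side of (4) equals $1/(w^h+w)$ with $w=1/\xi_j$. Hence $w^h+w\in\mathbb F_h$, which forces $w\in\mathbb F_q$, a contradiction.

Equation (4) is separable in $x_{j+1}$. By Kummer's theorem [22], the point $(\xi_1,\dots,\xi_j)$ thus defines a place of $F_j$ with residue field $\mathbb K_j=\mathbb F_q(\xi_1,\dots,\xi_j)$. Let $\kappa_j$ be its degree.

The roots of (4) differ by elements of $\mathbb F_h$. So the Frobenius map of $\mathbb K_j$ adds an element of $\mathbb F_h$ to $\xi_{j+1}$, and its square fixes $\xi_{j+1}$. Therefore $\kappa_{j+1}\in\{\kappa_j,2\kappa_j\}$. Since (4) is additive in $x_{j+1}$, a root can be found by linear algebra in $\mathbb K_j$ or in its quadratic extension.

The ratio $\kappa_j/N_j$ starts at 1 or more, and falls by a factor of at least $h/2$ in each step. Stop at the first $j$ with $\kappa_j\le\epsilon N_j/20$, and use $F_j$ with this place as $P_*$. Then $j\ge2$ and $\kappa_j+2g_j\le\epsilon N_j/10$. By the choice of $j$,
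$$\kappa_j\ge\kappa_{j-1}>\frac{\epsilon N_{j-1}}{20}=\frac{\epsilon N_j}{20h},$$
so $N_j=O(\kappa_j)$.

Finally, $\kappa_12^{j-2}\ge\kappa_{j-1}>\epsilon N_{j-1}/20\ge h^{j-2}$. This gives $2^{(e-1)(j-2)}\le\kappa_1$, and hence
$$\kappa_j\le2^{j-1}\kappa_1\le2\kappa_1^{1+\delta/2}.\qquad\blacksquare$$

## References

[1] J. Jiang and K. R. Narayanan, "Algebraic soft-decision decoding of Reed–Solomon codes using bit-level soft information," arXiv:cs/0611090, 2006.

[2] N. Nisan and D. Zuckerman, "Randomness is linear in space," *J. Comput. Syst. Sci.*, 1996.

[3] J. Radhakrishnan and A. Ta-Shma, "Bounds for dispersers, extractors, and depth-two superconcentrators," *SIAM J. Discrete Math.*, 2000.

[4] S. Vadhan, *Pseudorandomness*, Found. Trends Theor. Comput. Sci., 2012.

[5] L. Trevisan, "Extractors and pseudorandom generators," *J. ACM*, 2001.

[6] C.-J. Lu, O. Reingold, S. Vadhan and A. Wigderson, "Extractors: optimal up to constant factors," *STOC*, 2003.

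[7] V. Guruswami, C. Umans and S. Vadhan, "Unbalanced expanders and randomness extractors from Parvaresh–Vardy codes," *J. ACM*, 2009.

[8] A. Ta-Shma, D. Zuckerman and S. Safra, "Extractors from Reed–Muller codes," *J. Comput. Syst. Sci.*, 2006.

[9] R. Shaltiel and C. Umans, "Simple extractors for all min-entropies and a new pseudorandom generator," *J. ACM*, 2005.

[10] D. Zuckerman, "Linear degree extractors and the inapproximability of Max Clique and Chromatic Number," *Theory Comput.*, 2007.

[11] A. Ta-Shma and D. Zuckerman, "Extractor codes," *IEEE Trans. Inf. Theory*, 2004.

[12] V. Guruswami and M. Sudan, "Improved decoding of Reed–Solomon and algebraic-geometry codes," *IEEE Trans. Inf. Theory*, 1999.

[13] R. Koetter and A. Vardy, "Algebraic soft-decision decoding of Reed–Solomon codes," *IEEE Trans. Inf. Theory*, 2003.

[14] F. Parvaresh and A. Vardy, "Correcting errors beyond the Guruswami–Sudan radius in polynomial time," *FOCS*, 2005.

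[15] V. Guruswami and A. Rudra, "Explicit codes achieving list decoding capacity: error-correction with optimal redundancy," *IEEE Trans. Inf. Theory*, 2008.

[16] V. Guruswami and A. Patthak, "Correlated algebraic-geometric codes: improved list decoding over bounded alphabets," *Math. Comp.*, 2008.

[17] J. Brakensiek, Y. Chen, A. Putterman, Z. Zhang and K. Z. Zheng, "Algorithmic list decoding of Reed–Solomon codes up to capacity," arXiv:2609.08005, 2026.

[18] F. G. Jeronimo, "Algorithmic list decoding at capacity and optimal proximity gaps for Reed–Solomon codes," arXiv:2609.05870, 2026.

[19] Z. Dvir and S. Lovett, "Subspace evasive sets," *STOC*, 2012.

[20] Z. Dvir, J. Kollár and S. Lovett, "Variety evasive sets," *Comput. Complexity*, 2014.

[21] V. Guruswami and S. Kopparty, "Explicit subspace designs," *Combinatorica*, 2016.

[22] H. Stichtenoth, *Algebraic Function Fields and Codes*, 2nd ed., Springer, 2009.

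[23] V. Shoup, "New algorithms for finding irreducible polynomials over finite fields," *Math. Comp.*, 1990.

[24] A. Garcia and H. Stichtenoth, "On the asymptotic behaviour of some towers of function fields over finite fields," *J. Number Theory*, 1996.

[25] K. Shum, I. Aleshnikov, P. V. Kumar, H. Stichtenoth and V. Deolalikar, "A low-complexity algorithm for the construction of algebraic-geometric codes better than the Gilbert–Varshamov bound," *IEEE Trans. Inf. Theory*, 2001.

[26] F. Hess, "Computing Riemann–Roch spaces in algebraic function fields and related topics," *J. Symbolic Comput.*, 2002.

[27] J. Heintz, "Definability and fast quantifier elimination in algebraically closed fields," *Theor. Comput. Sci.*, 1983.
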